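\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{qu}[te]{Question}
\newtheorem{con}[te]{Conjecture}
\numberwithin{equation}{section}

\def\x{{\mathbf x}}
\def\vv{{\mathbf v}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\S{{\mathbb S}}
\def\Q{{\mathcal Q}}
\def\les{\lessapprox}
\newcommand{\avg}{\mathop{\mathrm{avg}}}

\begin{document}

\title[Restriction to convex hypersurfaces]{On restriction of exponential sums to hypersurfaces with positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weighted Weyl sums of any degree $d\ge3$, restricted to a positively curved hypersurface, have square root cancellation in $L^p$ for $p\le d(d-1)+\frac{d-2}2$. This goes past the exponent $d(d-1)$ conjectured by Demeter and Langowski, which cannot be improved if the curvature is only assumed to be nonzero. For $d=3$ we reach $p=48/7$ with arbitrary coefficients, answering a question of Demeter, and the sharp exponent $p=7$ with bounded coefficients. The proofs combine decoupling on small cubes with Fourier decay along shadow boundaries.
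\end{abstract}

\maketitle

\section{Introduction}

Let $e(z)=e^{2\pi iz}$, $\gamma(n)=(n,n^2,\ldots,n^d)$ and
$$S(\x)=S_a(\x)=\sum_{|n|\le N}a_ne(\gamma(n)\cdot\x).$$
The paper \cite{DL} asks for which $p$ the inequality
\begin{equation}\label{main}
\|S\|_{L^p(d\sigma)}\lesssim_\epsilon N^\epsilon\|a\|_2
\end{equation}
holds for all $a_n\in\C$, when $\sigma$ is the surface measure of a compact smooth hypersurface $\Sigma\subset\R^d$. Throughout, $\Sigma$ is allowed to have a boundary. For the hyperplane $x_d=0$ the range is $p\le d(d-1)$, by the weighted form of Vinogradov's Mean Value Theorem \cite{BDG}. The following was proposed in \cite{DL}, and proved there for $d\le3$.

\begin{con}[\cite{DL}]\label{conj}
If $\Sigma$ has nonzero Gaussian curvature, then \eqref{main} holds for $p\le d(d-1)$.
\end{con}

There are saddle shaped hypersurfaces for which this range is the best possible. In \cite[Section 4]{D}, Demeter suggested that hypersurfaces with positive principal curvatures might be more tractable. He also asked whether for $d=3$ some, or perhaps all, of them satisfy \eqref{main} with an exponent larger than 6. We show that they all do, and that the gain grows with the degree.

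\begin{te}\label{T1}
Let $d\ge3$ and assume that all principal curvatures of $\Sigma$ are positive. Then \eqref{main} holds for
$$2\le p\le d(d-1)+\frac{d-2}{2}.$$
\end{te}

The test case put forward in \cite{D} is $L^7$ on the paraboloid $x_3=x_1^2+x_2^2$. It was left open there even for $a_n=1$. In three dimensions we can say more than in Theorem \ref{T1}.

\begin{te}\label{T2}
Let $\Sigma\subset\R^3$ have positive principal curvatures.

(a) Inequality \eqref{main} holds for $2\le p\le 48/7$.

(b) We have $\|S\|_{L^7(d\sigma)}\lesssim_\epsilon N^{\frac12+\epsilon}\|a\|_\infty$. The exponent 7 cannot be increased if $\Sigma$ has a horizontal tangent plane at an interior point.
\end{te}

We do not prove \eqref{main} for arbitrary coefficients when $d=3$ and $48/7<p\le7$, and we do not claim that Theorem \ref{T1} is sharp. Section \ref{s2} shows that its gain over $d(d-1)$ has the correct order of magnitude, as it can never exceed $2d$.
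\smallskip

The proof of Theorem \ref{T1} is in Section \ref{s3}. We first show that $L^{d(d-1)}$ square root cancellation holds on every cube with side $1/N$. Curvature raises this exponent when we average over the $1/N$-neighborhood of $\Sigma$. To pass from the neighborhood to $\Sigma$ itself, we sort the points of $\Sigma$ according to their normal. The delicate points are those where the $x_1$ axis is almost tangent. They lie near the boundary of the shadow cast by $\Sigma$ along this axis. Convexity makes this boundary curved, and that gives a power saving in $L^{d(d-1)}$. Theorem \ref{T2} is proved in Section \ref{s4}, where part (b) needs in addition a count of lattice points.
\smallskip

Several ingredients have earlier origins. The use of Fourier decay together with the majorant property of even moments comes from \cite{DL}. Exploiting periodicity between successive decouplings goes back to Bourgain \cite{B}. Splitting a square function into its mean and its oscillating part is the basis of the high-low method \cite{GMW}, and the translation of variables in Lemma \ref{count} is modeled on \cite{W1}. The closest recent results concern flat regions. Sharp moments for bounded coefficients on boxes with one short side appear in \cite{GM} and \cite{JO}, and \cite{W2} proves the sharp tenth moment on the plane $x_1=0$ for $d=3$, $a_n=1$. We do not use these. We are not aware of an earlier estimate of the form \eqref{main} with $p>d(d-1)$ on a curved hypersurface in dimension $d\ge3$.

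\section{Lower bounds}\label{s2}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, $p$, $\Sigma$ and on any auxiliary $\epsilon$. We write $A\les B$ if $A\lesssim_\epsilon N^\epsilon B$ for each $\epsilon>0$. A quantity is negligible if it is $O(N^{-A})$ for each $A$. All boxes have sides parallel to the axes, $\avg_B$ is the average over $B$, and $e_1,\ldots,e_d$ is the standard basis.

\begin{te}\label{T3}
Assume that $\|S\|_{L^p(d\sigma)}\les N^{1/2}$ whenever $|a_n|=1$.

(a) If $e_d$ is normal to $\Sigma$ at an interior point, then $p\le7$ for $d=3$, and $p\le d(d+1)-6$ for $d\ge4$.

(b) If $\Sigma$ is a neighborhood of the origin in $x_d=\sum_{j=1}^{d-1}x_jx_{d-j}$, which has nonzero Gaussian curvature, then $p\le d(d-1)$.
\end{te}
\begin{proof}
Let $B$ be any box with sides $cN^{-1},\ldots,cN^{-d}$, with $c$ small, and with center $\x_0$. Taking $a_n=e(-\gamma(n)\cdot\x_0)$ gives $|S|\gtrsim N$ on $B$. Hence $\sigma(B)\les N^{-p/2}$.

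In (a) we translate $\Sigma$ so that $x_d=O(x_1^2+\ldots+x_{d-1}^2)$ on it. If $d=3$, the points with $|x_1|\le c'N^{-3/2}$ and $|x_2|\le c'N^{-2}$ lie in one such box. If $d\ge4$, the points with $|x_j|\le c'N^{-\max(j,2)}$ for $j<d$ have total measure $\sim N^{-\frac{d(d-1)}2-1}$ and satisfy $x_d=O(N^{-4})$. They lie in $O(N^{d-4})$ boxes, so one box has $\sigma(B)\gtrsim N^{3-\frac{d(d+1)}2}$.

In (b) we use the points with $|x_j|\le c'N^{-j}$ for $j<d$.
\end{proof}

\section{Upper bounds in all dimensions}\label{s3}

We split the sum dyadically. Replacing $n$ with $-n$ amounts to reflecting $\Sigma$. We may thus assume that $N$ is a large power of 2, that $a$ is supported in $[N,2N]$, and that $\|a\|_2\le1$. Translating $\x$ only modulates the coefficients, so each estimate below holds uniformly for all translates of the domain. Put
$$q=d(d-1),\qquad \kappa=1-\frac2d.$$

For even $p$ let $r(k)\ge0$ be the Fourier coefficients of $|S_{|a|}|^p$. They dominate those of $|S_a|^p$. Define
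$$R_p(a;K_1,\ldots,K_d)=\sum_{|k_j|\le K_j}r(k).$$
Lemma \ref{maj} relates this to averages over boxes with sides $1/K_j$. We begin with the estimate on small cubes.

\begin{pr}\label{cube}
If $1\le K\le N$ and $p\in[q,q+2d]$ is even, then
$$R_p(a;K,\ldots,K)\les K^{\frac{p-q}2}.$$
In particular $\avg_B|S|^q\les1$ for each cube $B$ with side $1/N$.
\end{pr}
\begin{proof}
Let us first take $p=q$. Fix $c=2^{-d-1}$. For $1\le j\le d-1$ let $R^{(j)}(a)$ be the sum of $r(k)$ over those $k$ for which
$$k_1=\ldots=k_{j-1}=0,\qquad |k_i|\le cN\ \text{ for }i>j.$$
There is no condition on $k_j$. Thus $R^{(j)}=R_q$ with $K_i=N^{-d}$ for $i<j$, $K_j=CN^j$ and $K_i=cN$ for $i>j$.

We bound $R^{(j)}(a)$ by an average over a box, freeze $x_j$, and apply Theorem \ref{dec} in the other $d-1$ variables with $D=N^{\frac j{d-1}}$. This is allowed, since for $i\ne j$ the $i$th side is $\gtrsim N^{j-i}$. Minkowski's inequality in $x_j$ and Lemma \ref{maj} give
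\begin{equation}\label{step}
R^{(j)}(a)^{2/q}\les\sum_IR^{(j)}(a1_I)^{2/q},
\end{equation}
where the intervals $I$ have length $\ell=N^{1-\frac j{d-1}}$.

Let $j\le d-2$, let $N_0\in I$, and let $k=\sum_{s=1}^{q}\pm\gamma(n_s)$ contribute to $R^{(j)}(a1_I)$. Here $n_s\in I$, and half of the signs are positive. The binomial formula gives
$$\sum_{s=1}^q\pm(n_s-N_0)^d=\sum_{i=j}^d\binom di(-N_0)^{d-i}k_i.$$
The left hand side is at most $q\ell^d=qN^{d-j-\frac j{d-1}}$ in absolute value. The terms with $i>j$ add up to at most $N_0^{d-j}/2$. This forces $k_j=0$, and therefore
$$R^{(j)}(a1_I)\le R^{(j+1)}(a1_I).$$
We now apply \eqref{step} successively for $j=1,\ldots,d-1$. The last step has $\ell=1$, so $R^{(1)}(a)\les1$. With Lemma \ref{maj}, this proves the case $p=q$ for all $K\le N$.

Next, \eqref{vmv} shows that the average of $|S_{|a|}|^{q+2d}$ over a cube with side $1/K$ is $\les K^d$. The remaining exponents follow from H\"older's inequality.
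\end{proof}

Each pair of nonzero curvatures lets us raise the exponent by two.

\begin{pr}\label{nbhd}
Assume $\Sigma$ has at least $m$ nonzero principal curvatures at each point, and let $p=q+2\lfloor m/2\rfloor$. Then the integral of $|S|^p$ over the $C/N$-neighborhood of $\Sigma$ is $\les N^{-1}$.
\end{pr}
\begin{proof}
Let $\tilde\sigma\ge\sigma$ be a smooth compactly supported measure on a slightly larger hypersurface. Then $|\widehat{\tilde\sigma}(k)|\lesssim(1+|k|)^{-m/2}$, see \cite[Chapter VIII]{S}. The indicator function of the neighborhood is $\lesssim N^{-1}\tilde\sigma*\psi$, for some $\psi\ge0$ with $\|\psi\|_1\lesssim1$ and with $\widehat\psi$ supported in $|k|\le N$. Summing over dyadic $K$, our integral is
$$\lesssim N^{-1}\sum_{1\le K\le N}K^{-m/2}R_p(a;K,\ldots,K)\les N^{-1}.\qedhere$$
\end{proof}

For the rest of this section and in the next, $\Sigma$ has positive principal curvatures. A small enough piece of it can be glued to an osculating ellipsoid using a cutoff. We may therefore assume that $\Sigma$ is the entire boundary of a smooth convex body with positive curvatures. The Gauss map $\nu:\Sigma\to\S^{d-1}$ is then a diffeomorphism, and
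\begin{equation}\label{mono}
(\nu(\x)-\nu(\x'))\cdot(\x-\x')\gtrsim|\x-\x'|^2\qquad\text{for }\x,\x'\in\Sigma.
\end{equation}

Let $\Q=\prod_{j=1}^d[-N^{-j},N^{-j}]$. Its translates are called cells. For dyadic $K$ we define
$$\Sigma_K=\Big\{\x\in\Sigma:\ \frac1{2K}<\max_j|\nu_j|\min(|\nu_j|,N^{-j})\le\frac1K\Big\},\qquad E_p(K)=\int_{\Sigma_K}|S|^pd\sigma.$$
Only the values $N\le K\lesssim N^d$ occur, so it suffices to estimate each $E_p(K)$ separately. On $\Sigma_K$ we have
\begin{equation}\label{rho}
|\nu_j|\le\rho_j:=\max(N^j/K,K^{-1/2})\quad\text{for all }j,
\end{equation}
and at each point $|\nu_i|\ge\rho_i/2$ for at least one $i$.

\begin{lem}\label{dens}
Let $w_K=\min(K,N\sqrt K)$. For each measurable $U\subset\Sigma_K$ and $p\ge1$,
$$\int_U|S|^pd\sigma\lesssim w_K\sup_{\vv\in\R^d}\int_{U+\Q+\vv}|S|^pd\x.$$
\end{lem}
\begin{proof}
If $\x,\x'\in\Sigma_K$ lie in the same cell, then \eqref{mono} and \eqref{rho} give
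$$|\x-\x'|^2\lesssim K^{-1/2}|\x-\x'|+K^{-1}.$$
So the part of $\Sigma_K$ inside the cell fits in a box with sides $O(\delta_j)$, where $\delta_j=\min(N^{-j},K^{-1/2})$.

On the set where $|\nu_i|\ge\rho_i/2$, the projection along $e_i$ is at most two-to-one. Its Jacobian is $\gtrsim\rho_i=(K\delta_i)^{-1}$. Hence the measure of $\Sigma_K$ inside the cell is
$$\lesssim K\prod_j\delta_j\lesssim|\Q|\,K\min(1,NK^{-1/2}).$$
Now use Lemma \ref{cell}.
\end{proof}

Three estimates follow at once. The first two are
\begin{equation}\label{E1}
E_{q+2d}(K)\les w_K,\qquad E_{q+2\lfloor\frac{d-1}2\rfloor}(K)\les \frac KN,
\end{equation}
by \eqref{vmv} and Proposition \ref{nbhd}. The third is
\begin{equation}\label{E2}
E_q(K)\les\frac N{\sqrt K}\qquad\text{if }K\ge N^2.
\end{equation}
To see it, pick $1\le m\le d-2$ with $N^{m+1}\le K\lesssim N^{m+2}$. By \eqref{rho} we have $|\nu_j|\le1/N$ for $j\le m$, and $|\nu_{m+1}|\lesssim N^{m+1}/K$. So $\Sigma_K+\Q$ is covered by $O(N^d/K)$ cubes with side $1/N$. Proposition \ref{cube} gives $E_q(K)\les w_K/K$.
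\smallskip

These bounds gain nothing when $K\sim N^2$. To deal with this range we slice $\Sigma$ near its shadow boundary $\nu_1=0$. For $\omega=(\omega_2,\ldots,\omega_d)\in\S^{d-2}$ and $|t|\le t_0$, with $t_0$ a small constant, let
$$c_t(\omega)=\nu^{-1}\big(t,\sqrt{1-t^2}\,\omega\big).$$
The last $d-1$ coordinates of $c_0$ parametrize the boundary of the shadow of our convex body, with $\omega$ as the normal. This boundary has positive curvatures. Indeed, the differential of $\nu^{-1}$ is positive definite on $\nu^\perp$, and so is its compression to $\nu^\perp\cap e_1^\perp$.

Assume $|t'-t|\le1/N$. By the inverse function theorem,
\begin{equation}\label{cover}
c_{t'}(\omega)=c_t(\omega')+\xi e_1+s(0,\omega),\qquad|\omega'-\omega|+|\xi|\lesssim\frac1N,\qquad|s|\lesssim\frac{|t|}N+\frac1{N^2}.
\end{equation}
For the bound on $s$, take the inner product with the normal at $c_{t'}(\omega)$. This gives $\xi t'+s\sqrt{1-t'^2}=O(N^{-2})$.

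Fix a smooth compactly supported $\eta\ge0$. Let $\mu=\mu_{t,\beta}$ be the push-forward of the measure $\eta(\omega_2/\beta)d\omega$ under $c_t$. We also put
$$B_L=[-1/N,1/N]\times[-1/L,1/L]^{d-1}.$$

\begin{pr}\label{slice}
Let $1/N\le\beta\le1$, $|t|\le\min(\beta,t_0)$ and $N/\beta\le L\le N^2$. Then
$$\int\avg_{\x+B_L}|S|^q\,d\mu(\x)\les\beta\,(1+L^{d/2}N^{1-d}).$$
\end{pr}
\begin{proof}
As in Proposition \ref{nbhd}, the left hand side is $\lesssim\sum r(k)|\widehat\mu(k)|$, where the sum is over $|k_1|\le N$ and $|k_2|,\ldots,|k_d|\le L$. Fix $\epsilon>0$. Since $|\widehat\mu|\lesssim\beta$, the terms with $|k|\le N^{1+\epsilon}$ contribute $\les N^{O(\epsilon)}\beta$, by Proposition \ref{cube} and Lemma \ref{maj}.

For the other terms we make two claims.
\begin{enumerate}
\item[(i)] We have $|\widehat\mu(k)|\lesssim|k|^{-\frac{d-2}2}$.
\item[(ii)] $\widehat\mu(k)$ is negligible if $|k_2|\ge N^\epsilon(\beta|k|+N)$.
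\end{enumerate}

For (i), write $\eta(\omega_2/\beta)=\int\beta\widehat\eta(\beta\xi)e(\xi\omega_2)d\xi$. The range $|\xi|\ge t_0|k|$ is negligible, since $\beta|k|\ge N^\epsilon$. In the remaining range, the phase $|k|^{-1}(k\cdot c_t(\omega)-\xi\omega_2)$ is a small smooth perturbation of a height function on the boundary of the shadow. Its critical points are nondegenerate, and (i) follows from stationary phase.

For (ii), let $k^\perp$ be the component of $(k_2,\ldots,k_d)$ orthogonal to $\omega$. The positivity noted above gives
$$|\nabla_\omega(k\cdot c_t)|\ge c|k^\perp|-C(|k_1|+|t||k|).$$
On the support of $\mu$ we have $|k^\perp|\ge|k_2|-C\beta|k|$, so the gradient is $\gtrsim|k_2|$. Rescale balls of radius $\beta$ to unit size. The gradient becomes $\gtrsim\beta|k_2|\ge N^\epsilon$, while the higher derivatives are $O(\beta^2|k|)=O(\beta|k_2|)$. Integration by parts proves (ii).

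By (i), (ii), Proposition \ref{cube} and Lemma \ref{maj}, the terms with $|k|\sim\Lambda$, where $N\le\Lambda\lesssim L$, contribute
$$\les N^{O(\epsilon)}\Lambda^{-\frac{d-2}2}\Big(1+\frac{\beta\Lambda}N\Big)\Big(\frac\Lambda N\Big)^{d-2}\lesssim N^{O(\epsilon)}\beta L^{d/2}N^{1-d}.\qedhere$$
\end{proof}

We now transfer this to $\Sigma_K$. Let $W_K=\max(N^2,N\sqrt K)$.

\begin{pr}\label{fold}
Let $K\ge N/t_0$, $1/N\le\beta\le1$ and $N/\beta\le L\le\min(K,N^2)$. Then
$$\int_{\Sigma_K\cap\{|\nu_2|\le\beta\}}|S|^qd\sigma\les\frac{W_K\beta}{NL}\,(1+L^{d/2}N^{1-d}).$$
\end{pr}
\begin{proof}
Let $U$ be the domain of integration and let $\rho=\max(N/K,1/N)$. Note that $\rho\le\beta$, and that $|\nu_1|\le\rho$ on $U$. By \eqref{cover}, the set $U+\Q$ is covered by $O(N\rho)$ sets
$$V_t=\{c_t(\omega):|\omega_2|\le C\beta\}+CB_L,\qquad|t|\le\rho.$$

Take $\eta=1$ on a large interval. Each $\x\in V_t$ satisfies $\mu(\x+C'B_L)\gtrsim L^{-(d-2)}$. Since $|B_L|\sim N^{-1}L^{-(d-1)}$, it follows that
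$$\int_{V_t}|S|^q\lesssim\frac1{NL}\int\avg_{\x+C'B_L}|S|^q\,d\mu(\x).$$
We conclude using Lemma \ref{dens}, Proposition \ref{slice} and the identity $w_KN\rho=W_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $p=q+\frac{d-2}2$, so that $p=(1-\theta)q+\theta(q+2d)$ with $\theta=\kappa/4$. Observe that $L^{d/2}N^{1-d}\le1$ when $L\le N^{1+\kappa}$. There are three regimes.
\smallskip

1. Let $K\le N^{1+\kappa}$. Proposition \ref{fold} with $\beta=1$ and $L=K$ gives $E_q(K)\les N/K$. For $K<N/t_0$ the same bound follows from \eqref{E1}. Cauchy--Schwarz and the second bound in \eqref{E1} give
\begin{equation}\label{low}
E_{q+\lfloor\frac{d-1}2\rfloor}(K)\les1.
\end{equation}
This exponent is at least $p$.
\smallskip

2. Let $N^{1+\kappa}\le K\le N^{2+2\kappa}$. We take
$$L=N^{1+\kappa},\qquad\beta=\min\big(1,\max(N^2/K,N^{-\kappa})\big).$$
By \eqref{rho}, $|\nu_2|\le\beta$ on all of $\Sigma_K$. Also $W_K\beta\le N^2$. Proposition \ref{fold} gives $E_q(K)\les N^{-\kappa}$, while $E_{q+2d}(K)\les N^{2+\kappa}$ by \eqref{E1}. Thus
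$$E_p(K)\les N^{-\kappa+(2+2\kappa)\theta}\le1.$$

3. Let $K\ge N^{2+2\kappa}$. By \eqref{E1} and \eqref{E2},
$$E_p(K)\les NK^{\theta-\frac12}\le N^{1-(1+\kappa)(1-\frac\kappa2)}\le1.\qedhere$$
\end{proof}

\section{Upper bounds in three dimensions}\label{s4}

Now $d=3$, $q=6$ and $\kappa=1/3$. Two regimes are settled in $L^7$ for arbitrary coefficients.

If $K\le N^{4/3}$, then $E_7(K)\les1$ by \eqref{low}.

If $K\ge N^{7/3}$, we use Proposition \ref{fold} with $\beta=\max(N^2/K,1/N)\le N^{-1/3}$ and $L=N/\beta$. Since $W_K\lesssim N^2\beta^{-1/2}$, it gives
$$E_6(K)\les\beta^{3/2}+N^{-1/2}\lesssim N^{-1/2}.$$
As $|S|\lesssim N^{1/2}$, we again have $E_7(K)\les1$.

From now on we assume that $N^{4/3}\le K\le N^{7/3}$.

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Proposition \ref{fold} with $\beta=\min(1,N^2/K)$ and $L=N^{4/3}$ gives $E_6(K)\les N^{5/3}/W_K$. By \eqref{E1} we have $E_{12}(K)\les W_K$. Hence
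$$E_{48/7}(K)\le E_6(K)^{6/7}E_{12}(K)^{1/7}\les(N^2/W_K)^{5/7}\le1.\qedhere$$
\end{proof}

For part (b) we need a better eighth moment near the shadow boundary. Until the end of Proposition \ref{eight} we normalize by $|a_n|\le1$, and we assume
$$C_0N^{-1/3}\le\beta\le1,\qquad|t|\le N^{-1/3},$$
with $C_0$ large. The cutoff in $\mu=\mu_{t,\beta}$ is now supported in $1/8\le|s|\le8$, and equals 1 for $1/4\le|s|\le4$.

Write $c_t=(x,y,z)$, with derivatives taken in arc length on $\S^1$. The planar curve $(y,z)$ has nonzero curvature, and $(y',z')=\lambda(-\omega_3,\omega_2)+O(t)$ with $|\lambda|\sim1$. In particular $|z'|\sim\beta$ on the support of $\mu$. Van der Corput's lemma gives
\begin{equation}\label{vdc}
|\widehat\mu(0,k_2,k_3)|\lesssim\min(\beta,|k_2|^{-1/2}).
\end{equation}
Integration by parts on intervals of length $\beta$ shows that, for each small $\epsilon>0$, $\widehat\mu(k)$ is negligible unless
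\begin{equation}\label{stat}
|k_3|\le N^\epsilon\Big(\frac{|k_1|+|k_2|}\beta+\frac1{\beta^2}\Big).
\end{equation}

Let $M=N^{2/3}$ and $H=cN^{1/3}$, with $c$ small. Let $I\subset[N,2N]$ be an interval of length $\sim M$ containing at most $M$ integers. We split it into $D\sim M/H$ intervals $J$ of equal length between $H/2$ and $H$. Write $S_I$ and $S_J$ for the corresponding sums, and define the real valued function
$$F=\sum_J|S_J|^2-\sum_{n\in I}|a_n|^2.$$
The next lemma is the only place where boundedness of the coefficients is essential.

\begin{lem}\label{count}
We have $\int F^4d\mu\les\beta^{-1}H^2M^2$.
\end{lem}
\begin{proof}
The integral is at most $\sum|\widehat\mu(k)|$, where
$$k=\sum_{i=1}^4\big(\gamma(n_i+h_i)-\gamma(n_i)\big)$$
and the sum runs over $n_i\in I$ and $0<|h_i|\le H$. Fix $N_0\in I$. Then
$$k_2=2N_0k_1+O(MH),\qquad k_3=3N_0^2k_1+O(NMH),$$
and $MH=cN$. So if $k_1\ne0$ we have $|k_3|\sim N^2|k_1|$ and $|k_2|\lesssim N|k_1|$, which violates \eqref{stat}. We may thus assume $h_1+h_2+h_3+h_4=0$.

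Let $h=(h_1,h_2,h_3)$, and for $i\le3$ let $v_i=(2n_i+h_i)-(2n_4+h_4)$. The tuple is determined by $h$, $v$ and $n_4$, and $|v|\lesssim M$. With $Q_h(v)=\sum_{i=1}^3h_iv_i^2$ we compute
\begin{equation}\label{k3}
k_2=h\cdot v,\qquad4k_3=3Q_h(v)+6(2n_4+h_4)k_2+\sum_{i=1}^4h_i^3.
\end{equation}
In an orthonormal basis, the restriction of $Q_h$ to the plane $h^\perp$ has determinant
\begin{equation}\label{det}
\frac{h_1h_2h_3(h_1+h_2+h_3)}{|h|^2}=-\frac{h_1h_2h_3h_4}{|h|^2}\ne0.
\end{equation}
We distinguish two cases.
\smallskip

1. Assume $k_2=0$. By \eqref{stat} there are $O(N^\epsilon\beta^{-2})$ relevant values of $k_3$, each with weight $O(\beta)$. It suffices to show that each of them arises from $\les H^2M^2$ tuples.

There are $O(M)$ choices of $n_4$. If $4k_3\ne\sum h_i^3$, Lemma \ref{div} applied on the lattice $h^\perp\cap\Z^3$ leaves $\les1$ choices of $v$. The equality $4k_3=\sum h_i^3$ holds for only $O(H^2)$ choices of $h$, because
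$$\sum_{i=1}^4h_i^3=-3(h_1+h_2)(h_2+h_3)(h_1+h_3)$$
is a nonconstant polynomial. For those $h$, the vector $v$ lies on at most two lines, so it takes $O(M)$ values. The total is $\les M(H^3+H^2M)\lesssim H^2M^2$.
\smallskip

2. Assume $k_2=j\ne0$. For fixed $(h,v)$, increasing $n_4$ by one adds $3j$ to $k_3$. By \eqref{vdc} and \eqref{stat}, the sum over $n_4$ of the relevant terms is
\begin{equation}\label{n4}
\lesssim N^\epsilon\Big(\frac1\beta+\frac1{\beta^2|j|}\Big)\min(\beta,|j|^{-1/2})\lesssim\frac{N^\epsilon}{\beta|j|^{1/2}}.
\end{equation}

Suppose that some $n_4$ is relevant. Then $|k_3|\lesssim N^{2/3+\epsilon}|j|$, so \eqref{k3} gives $|j|\lesssim HM^2/N\lesssim M$. Now \eqref{stat} gives $|k_3|\lesssim M^2$. Using \eqref{k3} once more we find
\begin{equation}\label{sys}
h\cdot v=j,\qquad Q_h(v)=-4N_0j+O(M^2).
\end{equation}

We claim that for each $j$ there are $\les HM^2$ pairs $(h,v)$ satisfying \eqref{sys}. Fix $h$ and let $g=\gcd(h_1,h_2,h_3)$. The integer solutions of $h\cdot v=j$, if there are any, form a coset of a planar lattice with covolume $|h|/g$. This lattice contains the independent vectors $(h_2,-h_1,0)$ and $(h_3,0,-h_1)$, so it has a fundamental domain of diameter $O(H)$. Moving $v$ by $O(H)$ changes $Q_h(v)$ by $O(H^2M)=O(M^2)$.

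The number of $v$ is therefore at most $g/|h|$ times the area of the set of real $v$ with $|v|\lesssim M$ that satisfy \eqref{sys}, with a larger constant. This set lies between two ellipses or two hyperbolas. By \eqref{det}, its area is
$$\lesssim\frac{M^2|h|\log N}{|h_1h_2h_3h_4|^{1/2}}.$$

Next, $\sum|h_1h_2|^{-1/2}\lesssim\log N$ when $h_1+h_2$ is fixed. Applying this to both pairs $(h_1,h_2)$ and $(h_3,h_4)$, after dividing by $g$, gives
$$\sum_h\frac g{|h_1h_2h_3h_4|^{1/2}}\lesssim\sum_{g\le H}\frac1g\cdot\frac Hg\log^2N\les H.$$
This proves the claim.

With \eqref{n4}, the second case contributes
$$\les N^\epsilon\beta^{-1}HM^2\sum_{0<|j|\lesssim M}|j|^{-1/2}\lesssim N^\epsilon\beta^{-1}H^2M^2,$$
since $M\sim H^2$.
\end{proof}

Let $B'=[-N^{-1},N^{-1}]\times[-N^{-4/3},N^{-4/3}]\times[-\beta N^{-4/3},\beta N^{-4/3}]$ and
$$V_t'=\{c_t(\omega):\beta/3\le|\omega_2|\le3\beta\}+CB'.$$

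\begin{pr}\label{eight}
If $|a_n|\le1$, then $\int_{V_t'}|S|^8\les N^4\cdot N^{-5/3}$.
\end{pr}
\begin{proof}
We start with one interval $I$. Fix $\x$, let $\tau=(N^2H)^{-1}$, and write $f(s)=S_I(\x+se_3)$ and $f_J(s)=S_J(\x+se_3)$. Take a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and with $\widehat\psi$ compactly supported. Let $\phi$ be the probability density proportional to $|\psi(s/\tau)|^2$, and put
$$G=\int\sum_J|f_J|^2\phi.$$
The functions $f_J(s)\psi(s/\tau)$ have boundedly overlapping spectra, all inside one interval of length $O(D/\tau)$. Orthogonality and Bernstein's inequality give
$$\avg_{|s|\le\tau}|f|^2\lesssim G,\qquad\sup_{|s|\le\tau}|f|^2\lesssim DG.$$
If $G\le2M$, then $|f|^8\lesssim DM|f|^6$ on $[-\tau,\tau]$. If $G>2M$, then $G\le2\int F(\x+se_3)\phi(s)ds$. In both cases,
$$\avg_{|s|\le\tau}|f|^8\lesssim DM\avg_{|s|\le\tau}|f|^6+D^3\int F(\x+se_3)^4\phi(s)ds.$$

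We average this over translates of $B'$ and integrate against $\mu$. The box $B'$ is contained in $B_{N^{4/3}}$, with relative volume $\beta$. So Proposition \ref{slice} bounds the sixth moment by $\beta^{-1}\cdot\beta M^3$. Lemma \ref{count} handles the last term. We obtain
\begin{equation}\label{block}
\int\avg_{\x+B'}|S_I|^8d\mu(\x)\les DM^4+\beta^{-1}D^3H^2M^2\lesssim\beta^{-1}N^{1/3}M^4.
\end{equation}

Next we freeze $x_1$ and apply Theorem \ref{dec} on $B'$ to the curve $(n^2,n^3)$, with $p=8$ and with $\sim N/M$ intervals $I$. The sides of $B'$ are long enough, since $(N/M)^2N^{-2}=N^{-4/3}$ and $(N/M)^2N^{-3}\le\beta N^{-4/3}$. The tails of the weight are harmless, as \eqref{block} is translation invariant. Thus
$$\int\avg_{\x+B'}|S|^8d\mu(\x)\les\Big(\frac NM\Big)^5\beta^{-1}N^{1/3}M^4=\beta^{-1}N^{2/3}N^4.$$

Finally, since $|z'|\lesssim\beta$, each $\x\in V_t'$ satisfies $\mu(\x+C'B')\gtrsim N^{-4/3}$. So the integral over $V_t'$ is at most a constant times $N^{4/3}|B'|\sim\beta N^{-7/3}$ times the last bound.
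\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Sharpness is part of Theorem \ref{T3}. For the upper bound we normalize by $|a_n|\le(2N)^{-1/2}$, so that $\|a\|_2\le1$. Recall that $N^{4/3}\le K\le N^{7/3}$.

On the part of $\Sigma_K$ where $|\nu_2|\le2C_0N^{-1/3}$, Proposition \ref{fold} with $L=N^{4/3}$ bounds the sixth moment by $W_KN^{-8/3}\le N^{-1/2}$. So the seventh moment there is $\les1$.

The rest of $\Sigma_K$ splits into $O(\log N)$ pieces $U=\Sigma_K\cap\{\beta/2<|\nu_2|\le\beta\}$, with $C_0N^{-1/3}\le\beta\le1$. Proposition \ref{fold} gives
$$\int_U|S|^6d\sigma\les W_K\beta N^{-7/3}.$$

If $K\le N^2$, then by \eqref{cover} the set $U+\Q$ is covered by $O(N^2/K)$ families, each consisting of $O(1/\beta)$ translates of some $V_t'$. Lemma \ref{dens} and Proposition \ref{eight} give
$$\int_U|S|^8d\sigma\les N^2\beta^{-1}N^{-5/3}.$$
Since $W_K=N^2$, the product of the two bounds is 1.

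If $K\ge N^2$, then $|\nu_1|\le1/N$ on $U$, and $U+\Q\subset V_0'$ by \eqref{cover}. So the eighth moment is $\les W_KN^{-5/3}$. The product of the two bounds is now $K\beta/N^2$. By \eqref{rho}, this is $O(1)$ whenever $U$ is nonempty.

In either case, Cauchy--Schwarz gives $\int_U|S|^7d\sigma\les1$.
\end{proof}

\section{Related results and open questions}\label{s5}

The shadow boundary was the main source of difficulty. If there is none, we get a larger range, and the signs of the curvatures do not matter.

\begin{te}\label{T4}
Assume that $e_1$ is nowhere tangent to $\Sigma\subset\R^d$, and that $\Sigma$ has at least $m$ nonzero principal curvatures at each point. Then \eqref{main} holds for $p\le d(d-1)+2\lfloor m/2\rfloor$.
\end{te}
\begin{proof}
Locally $\Sigma$ is a graph over $(x_2,\ldots,x_d)$, so each cell has $\sigma$ measure $O(N|\Q|)$. Apply Lemma \ref{cell} and Proposition \ref{nbhd}.
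\end{proof}

For example, $L^8$ square root cancellation holds on every such surface in $\R^3$ with nonzero Gaussian curvature.
\smallskip

A one dimensional consequence of the $L^7$ inequality on the paraboloid was singled out in \cite[Section 4]{D}. It holds for arbitrary coefficients.

\begin{pr}
We have
$$\Big\|\sum_{|n|\le N}a_ne(n^2y+n^3y^2)\Big\|_{L^7(-1,1)}\les N^{3/14}\|a\|_2.$$
\end{pr}
\begin{proof}
We make the same reductions as in Section \ref{s3}. Split the curve $(0,y,y^2)$ into arcs $|y|\sim\beta$ with $1/N<\beta\le1$, and the arc $|y|\le\beta=1/N$. The part of such an arc inside a cell has length $O(N^3\beta^{-1}|\Q|)$. The arc is covered by $O(\beta N)$ cubes with side $1/N$. Lemma \ref{cell} and Proposition \ref{cube} show that the sixth moment is $\les N$. Now use $|S|\lesssim N^{1/2}$.
\end{proof}

Our count in Lemma \ref{count} translates all variables at once, so it does not adapt to sparse coefficients. This is what separates the two parts of Theorem \ref{T2}. In higher degrees, the examples in Section \ref{s2} suggest the following.

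\begin{qu}
Let $\Sigma$ have positive principal curvatures. Does \eqref{main} hold with $p=7$ when $d=3$, and with $p=d(d+1)-6$ when $d\ge4$?
\end{qu}

For $d=4$, Theorems \ref{T1} and \ref{T3} place the optimal exponent for the sphere between 13 and 14.

\section{Auxiliary results}\label{s6}

The following is the decoupling theorem of \cite{BD} and \cite{BDG} for nondegenerate curves, applied to $(t^{b_1},\ldots,t^{b_m})$ on $[1,2]$ and rescaled. The weight $w_B$ is comparable to 1 on $B$ and decays to a fixed high order away from it.

\begin{te}\label{dec}
Let $0<b_1<\ldots<b_m$ be integers and let $1\le D\le N$. Split $[N,2N]$ into intervals $I$ of length $\sim N/D$, and let $f_I(\x)=\sum_{n\in I}a_ne(\sum_in^{b_i}x_i)$. If the $i$th side of the box $B\subset\R^m$ is $\gtrsim D^mN^{-b_i}$ for each $i$, then for $p\ge m(m+1)$
$$\Big\|\sum_If_I\Big\|_{L^p(B)}\lesssim_\epsilon D^{\frac12-\frac{m(m+1)}{2p}+\epsilon}\Big(\sum_I\|f_I\|_{L^p(w_B)}^2\Big)^{1/2}.$$
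\end{te}

By periodicity, this contains the estimate
\begin{equation}\label{vmv}
\|S\|_{L^{d(d+1)}([0,1]^d)}\les\|a\|_2.
\end{equation}

\begin{lem}\label{maj}
Let $p$ be even and $K_j>0$. Let $B_0$ be the box centered at the origin with sides $1/K_j$. For each $\vv\in\R^d$,
$$\avg_{\vv+B_0}|S_a|^p\lesssim R_p(a;K_1,\ldots,K_d)\lesssim\avg_{B_0}|S_{|a|}|^p.$$
Moreover, multiplying each $K_j$ by $\lambda_j\ge1$ increases $R_p$ by at most a factor $C\prod_j\lambda_j$.
\end{lem}
\begin{proof}
For the first inequality, majorize $1_{B_0}$ by a nonnegative function with integral $O(|B_0|)$ and with Fourier support in $\prod_j[-K_j,K_j]$.

For the second, integrate $|S_{|a|}|^p$ against $\psi*\psi$, where $\psi$ is the $L^1$ normalized indicator function of $\frac14B_0$. The Fourier transform of $\psi*\psi$ is nonnegative, and is $\gtrsim1$ on $\prod_j[-K_j,K_j]$.

The last assertion follows from these two inequalities, since the new box is contained in $B_0$.
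\end{proof}

\begin{lem}\label{cell}
Let $\lambda$ be a positive measure carried by a bounded set $U$, such that $\lambda(\x+\Q)\le w|\Q|$ for each $\x$. Then for $p\ge1$
$$\int|S|^pd\lambda\lesssim w\sup_{\vv\in\R^d}\int_{U+\Q+\vv}|S|^pd\x.$$
\end{lem}
\begin{proof}
Let $\phi(\x)=|\Q|^{-1}(1+\sum_jN^j|x_j|)^{-2d}$. The location of the spectrum of $S$ gives $|S|^p\lesssim|S|^p*\phi$. Also $\phi\lesssim\phi*|\Q|^{-1}1_\Q$. It remains to note that $\lambda*|\Q|^{-1}1_\Q\le w1_{U+\Q}$ and $\|\phi\|_1\lesssim1$.
\end{proof}

The last lemma is classical. It follows from \cite[Lemma 3.5]{VW} after completing the square.

\begin{lem}\label{div}
Let $Q$ be a nondegenerate integral binary quadratic form and let $m\ne0$. If $m$ and the coefficients of $Q$ are $O(N^A)$, then $Q(u)=m$ has $O_{A,\epsilon}(N^\epsilon)$ solutions $u\in\Z^2$ with $|u|\le N^A$.
\end{lem}

\end{document}
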